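# Lossless and semiclassical Strichartz estimates for water waves below the Lipschitz threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Strichartz estimates for water waves of arbitrary size, over an arbitrary bottom, in every surface dimension $d$. For gravity waves we obtain the estimates of the flat linear equation, with no loss, at regularity $s>\frac d2+\frac34$ if $d\ge2$ and $s>\frac{11}8$ if $d=1$. For gravity-capillary waves with $d\geq 2$ we obtain the semiclassical estimates at regularity $s>\frac d2+\frac32$. This answers a question of Ai and a question of de Poyferré and Nguyen.

## 1. Introduction

### 1.1. Setting

The fluid occupies $\{(x,y)\in\mathcal O: y<\eta(t,x)\}$, where $\mathcal O\subset\mathbb R^d\times\mathbb R$ is a fixed connected open set. We always assume that $\mathcal O$ contains the strip $\{\eta-h\le y\le\eta\}$ for some $h>0$. Let $G(\eta)$ be the Dirichlet–Neumann operator, and put
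$$\zeta=\nabla\eta,\qquad B=\frac{\zeta\cdot\nabla\psi+G(\eta)\psi}{1+|\zeta|^2},\qquad V=\nabla\psi-B\zeta .$$
The water waves system is
$$\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+g\eta-\sigma_0\operatorname{div}\frac{\zeta}{\sqrt{1+|\zeta|^2}}+\frac12|\nabla\psi|^2-\frac12(1+|\zeta|^2)B^2=0 .$$
Here $\sigma_0=0$ for gravity waves and $\sigma_0=1$ for gravity-capillary waves. For gravity waves, $a=-\partial_yP|_{y=\eta}$ denotes the Taylor coefficient, $P$ being the pressure.

Alazard, Burq and Zuily [ABZ1, ABZ3] reduced both systems to a paradifferential equation
$$(\partial_t+T_V\cdot\nabla+iT_\gamma)u=f,\qquad \gamma=(A\xi\cdot\xi)^{m/2},\tag{1.1}$$
where

- $m=\frac12$ and $A=a^2\big((1+|\zeta|^2)\mathrm{Id}-\zeta\zeta^T\big)$ for gravity waves;
- $m=\frac32$ and $A=(\mathrm{Id}+\zeta\zeta^T)^{-1}$ for gravity-capillary waves.

Write $C^\alpha=B^\alpha_{\infty,\infty}$, with norm $|\cdot|_\alpha$. For gravity waves we measure $\mathbf U=(\eta,\psi,V,B)$ in
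$$\mathcal H^s=(H^{s+1/2})^2\times(H^s)^{d+1},\qquad \mathcal C^r=(C^{r+1/2})^2\times(C^r)^{d+1}.$$
Time norms are taken over $I=[0,T]$ with $T\le1$. A pair $(p,q)$ is *admissible* if $2<p<\infty$, $2\le q\le\infty$ and $\frac2p+\frac dq=\frac d2$.

An estimate has *gain* $\mu$ if it places $H^s$ solutions in $L^pC^{s-d/2+\mu}$, with $p=4$ for $d=1$ and $p=2$ for $d\ge2$. The flat gravity equation has gain $\frac18$ for $d=1$ and $\frac14-$ for $d\ge2$. With surface tension and $d\ge2$, the semiclassical gain is $\frac12-$.

### 1.2. Previous results

**Gravity waves.** Nguyen [N1] obtained the flat gain for $s>\frac d2+\frac53$ when $d=1$, and for $s>\frac d2+2$ when $d=2$.

At the rough level $s>\frac d2+1-\mu$, the gains $\mu=\frac1{24}-$ for $d=1$ and $\mu=\frac1{12}-$ for $d\ge2$ are due to [ABZ4]. Ai [A1] improved them to $\frac1{10}-$ and $\frac15-$. For $d=1$ and $s>\frac{11}8$, Ai [A2] reached $\frac18-$, but only with $L^2$ integrability in time. He left the $L^4$ estimate as an open question.

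In infinite depth, lower well-posedness thresholds are known by other methods. For $d=1$ see Ai, Ifrim and Tataru [AIT]. For $d\ge2$ and data small in a critical Besov norm, Ifrim, Pineau and Tataru [IPT] recently proved global well-posedness, with Strichartz type and bilinear bounds. They need $s\ge\frac d2+\frac7{12}$ for $d=2$, and they go down to scaling in higher dimensions. We do not improve the well-posedness thresholds in those regimes.

**Gravity-capillary waves.** For $d=1$ the semiclassical estimate at low regularity is in [ABZ2, N2]. For $d\ge2$, Nguyen [N1] proved it for $s>\frac d2+\frac52$.

At the rough level $s>\frac d2+2-\mu$, de Poyferré and Nguyen [PN2] obtained $\mu=\frac3{10}-$, and Ai [A3] obtained $\mu=\frac37-$. Ai's estimate reaches the semiclassical gain at $s>\frac d2+2$. Question (Q) of [PN1] asks whether the Cauchy problem is solvable for all $s>\frac d2+\frac32$. That paper reduces the question to the semiclassical estimate at this regularity.

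### 1.3. New results

**Theorem 1 (gravity waves).** Let $d\ge1$, $s>\frac d2+\frac34$ and $r>1$. Consider a smooth solution with $a\ge c>0$ and
$$\|\mathbf U\|_{L^\infty\mathcal H^s}+\|\mathbf U\|_{L^2\mathcal C^r}\le M .$$
Let $(p,q)$ be admissible and $s'\in\mathbb R$. Every solution $u\in C(I;H^{s'})$ of (1.1) satisfies
$$\|u\|_{L^pB^{s'-3/(2p)}_{q,2}}\le C\big(\|u(0)\|_{H^{s'}}+\|f\|_{L^1H^{s'}}\big).\tag{1.2}$$
If $p\le4$, then also
$$\|\mathbf U\|_{L^p\mathcal C^{s-d/2+1/(2p)}}\le C.\tag{1.3}$$
The constant depends only on $M,g,h,c,d$ and the exponents.

Estimate (1.2) is exactly the scale-invariant estimate for $e^{-it|D|^{1/2}}$.

**Theorem 2 (gravity-capillary waves).** Let $d\ge1$, $s>\frac d2+\frac32$ and $r>2$. Consider a solution with
$$\|(\eta,\psi)\|_{L^\infty(H^{s+1/2}\times H^s)}+\|(\eta,\psi)\|_{L^2(C^{r+1/2}\times C^r)}\le M .$$
Let $(p,q)$ be admissible and $s'\in\mathbb R$. Every solution of (1.1) satisfies
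$$\sup_k2^{k(s'-1/p)}\|\Delta_ku\|_{L^pL^q}\le C\big(\|u\|_{L^\infty H^{s'}}+\|f\|_{L^1H^{s'-1/2}}\big).\tag{1.4}$$
Moreover,
$$\|(\eta,\psi)\|_{L^p(C^{\rho+1/2}\times C^\rho)}\le C\qquad\text{for }\rho<s-\tfrac d2+\tfrac1p .\tag{1.5}$$
The constant depends only on $M,g,h,d$ and the exponents.

In the following ranges, the conclusions recover the Hölder norms assumed in the hypotheses. The existence schemes of [ABZ4, PN1] then apply.

**Corollary 3.**

(a) Let $\sigma_0=0$, $d\ge2$, $s>\frac d2+\frac34$ and $1<r<s-\frac d2+\frac14$. Data in $\mathcal H^s$ satisfying the depth and Taylor conditions give a unique local solution in $C\mathcal H^s\cap L^2\mathcal C^r$.

(b) Let $\sigma_0=0$, $d=1$ and $s>\frac{11}8$. The local solutions of [A2] belong to $L^4\mathcal C^{s-3/8}$.

(c) Let $\sigma_0=1$, $d\ge2$, $s>\frac d2+\frac32$ and $2<r<s-\frac d2+\frac12$. Data in $H^{s+1/2}\times H^s$ satisfying the depth condition give a unique local solution in $L^\infty(H^{s+1/2}\times H^s)\cap L^2(C^{r+1/2}\times C^r)$.

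For large three-dimensional waves ($d=2$), the comparison is as follows.

| | Gravity | Gravity-capillary |
|---|---|---|
| Nguyen [N1] | gain $\frac14-$, $s>3$ | gain $\frac12-$, $s>\frac72$ |
| Ai [A1, A3] | gain $\frac15-$, $s>\frac95$ | gain $\frac37-$, $s>\frac{18}7$ |
| This paper | gain $\frac14-$, $s>\frac74$ | gain $\frac12-$, $s>\frac52$ |

### 1.4. Method

Both proofs use coordinates defined by a linear paradifferential fixed point equation.

With surface tension, $A$ is the inverse metric of the free surface. By the Gauss equation its curvature involves only two derivatives of $\eta$. As with harmonic coordinates [DK], the metric therefore gains a derivative in suitable coordinates. This replaces the one-dimensional flattening of [ABZ2, N2].

For gravity waves we start from Ai's observation [A1] that $V$ is a material derivative up to a smoother term. We use it to build coordinates in which the transport field gains half a derivative, in the spirit of Wu [W]. We then show that the new dispersive symbol is also a material derivative up to a smoother term. A bounded normal form removes its rough part. Related paradifferential normal forms appear in [AIT, IPT].

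## 2. Calculus at one frequency

Let $\chi_0$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $S_k=\chi_0(2^{-k}D)$, $\Delta_0=S_0$, and $\Delta_k=S_k-S_{k-1}$ for $k\geq1$. We write $u_k=\Delta_ku$ and
$$T_\sigma=\sum_{k\ge1}(S_{k-3}\sigma)(x,D)\Delta_k,\qquad L_Z=\partial_t+Z\cdot\nabla .$$
We use Bony's calculus [B] freely. For $0<\rho\le1$, $[\,\cdot\,]_\rho$ is the Hölder or Lipschitz seminorm in $x$. A prime on a map denotes its Jacobian matrix.

Symbols are smooth in $\xi$. They are either supported in a fixed compact set of $\xi$, or homogeneous, in which case we measure them on a fixed annulus. A norm in $x$ of a symbol includes a supremum over $\xi$ and over sufficiently many $\xi$-derivatives.

Given $\lambda\geq1$, put $\mathrm{Op}(\sigma)=\sigma(x,D/\lambda)$. An operator is $O(\beta)$ if its norm on every $L^q$, $1\le q\le\infty$, is $\lesssim\beta$.

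**Lemma 4.** The following hold for compactly supported symbols.

(a) $\mathrm{Op}(\sigma)=O(\|\sigma\|_\infty)$, and $\mathrm{Op}(\sigma)$ differs from the corresponding Weyl operator by $O(\lambda^{-\rho}[\sigma]_\rho)$. Also
$$\mathrm{Op}(\sigma_1)\mathrm{Op}(\sigma_2)-\mathrm{Op}(\sigma_1\sigma_2)=O(\lambda^{-\rho}\|\sigma_1\|_\infty[\sigma_2]_\rho).$$

(b) $[L_Z,\mathrm{Op}(\sigma)]=\mathrm{Op}(L_Z\sigma)+O(\|\nabla Z\|_\infty\|\sigma\|_\infty)$.

(c) Suppose $\|\kappa'-\mathrm{Id}\|_\infty\le\frac12$. Put $\mathcal Ku=u\circ\kappa^{-1}$ and $\sigma^\kappa(\kappa(x),\xi)=\sigma(x,\kappa'(x)^T\xi)$. Then
$$\mathcal K\,\mathrm{Op}(\sigma)\mathcal K^{-1}-\mathrm{Op}(\sigma^\kappa)=O(\lambda^{-\rho}[\kappa']_\rho\|\sigma\|_\infty).$$

*Proof.* The kernel of $\mathrm{Op}(\sigma)$ is $\lambda^dK(x,\lambda(x-y))$, where $K(x,z)$ and $\nabla_zK$ decay rapidly in $z$. We apply Schur's test in each case.

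For (a), the Weyl kernel has $(x+y)/2$ as the first argument of $K$. The composition error has kernel
$$\lambda^{2d}\int K_1(x,\lambda(x-z))\big(K_2(z,\lambda(z-y))-K_2(x,\lambda(z-y))\big)\,dz .$$

The error in (b) has kernel
$$\lambda^{d+1}(Z(x)-Z(y))\cdot\nabla_zK+\lambda^d\operatorname{div}Z(y)\,K,$$
with $K$ and $\nabla_zK$ evaluated at $(x,\lambda(x-y))$.

For (c), the kernel of $\mathcal K^{-1}\mathrm{Op}(\sigma^\kappa)\mathcal K$ is
$$\lambda^dK\big(x,\lambda\kappa'(x)^{-1}(\kappa(x)-\kappa(y))\big)\frac{\det\kappa'(y)}{\det\kappa'(x)} .$$
The quotient is $1+O([\kappa']_\rho|x-y|^\rho)$. The vector $\kappa'(x)^{-1}(\kappa(x)-\kappa(y))$ equals $x-y+O([\kappa']_\rho|x-y|^{1+\rho})$. Every point of the segment joining it to $x-y$ has length comparable to $|x-y|$. The mean value theorem gives (c). ∎

Fix real smooth cutoffs $\chi,\chi_1$, compactly supported away from $0$, such that

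- $\chi=1$ for $2^{-10}\le|\xi|\le2^{10}$;
- $\chi_1=1$ for $\frac18\le|\xi|\le8$, and $\chi_1$ is supported in $\frac1{16}\le|\xi|\le16$.

Put $\Pi=\mathrm{Op}(\chi_1)$ and $\gamma_A=\chi(\xi)(A\xi\cdot\xi)^{m/2}$.

**Lemma 5.** Let $u$ solve (1.1), with $A$ bounded and uniformly positive. Let $\kappa(t,\cdot)$ satisfy $\|\kappa'-\mathrm{Id}\|_\infty\le\frac12$ and $[\kappa']_{1/4}\lesssim1$. Define
$$Z=(L_V\kappa)\circ\kappa^{-1},\qquad A^\kappa=(\kappa'A\kappa'^T)\circ\kappa^{-1}.$$
For large $\lambda=2^k$, put $v=\mathcal Ku_k$ and $\mathsf u_k=\sum_{|j-k|\le3}\|u_j\|_2$. At each time,
$$\|v\|_q\simeq\|u_k\|_q,\qquad\|(1-\Pi)v\|_q\lesssim\lambda^{-1/4}\|v\|_q,\tag{2.1}$$
and for $0<\rho\le1$,
$$\|(L_Z+i\lambda^m\mathrm{Op}(\gamma_{A^\kappa}))v\|_2\lesssim\|f_k\|_2+\Big(\|\nabla V\|_\infty+\lambda^{m-\rho}([A]_\rho+[\kappa']_\rho)\Big)\mathsf u_k .\tag{2.2}$$

*Proof.* Choose $\chi_2=1$ on $\frac12\le|\xi|\le2$, supported in $\frac14\le|\xi|\le4$. Then $u_k=\mathrm{Op}(\chi_2)u_k$ and $\chi_1\chi_2^\kappa=\chi_2^\kappa$. Lemma 4(a),(c) gives
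$$\|(1-\Pi)v\|_q\lesssim\lambda^{-\rho}[\kappa']_\rho\|v\|_q,\tag{2.3}$$
and (2.1) follows.

Only the terms $(S_{j-3}\gamma)(x,D)u_j$ with $|j-k|\le3$ contribute to $\Delta_kT_\gamma u$. Replace $S_{j-3}\gamma$ by $\gamma$, and commute $\Delta_k$ using Lemma 4(a). Treat $V\cdot\xi$ in the same way, with $\rho=1$. This gives
$$\|(L_V+i\lambda^m\mathrm{Op}(\gamma_A))u_k\|_2\lesssim\|f_k\|_2+(\|\nabla V\|_\infty+\lambda^{m-\rho}[A]_\rho)\mathsf u_k .\tag{2.4}$$

Now apply $\mathcal K$, using $\mathcal KL_V=L_Z\mathcal K$ and Lemma 4(c). The symbols $(\gamma_A)^\kappa$ and $\gamma_{A^\kappa}$ agree on the support of $\chi_1$. Their difference therefore acts only on $(1-\Pi)v$, which is bounded by (2.3). ∎

## 3. A model Strichartz estimate

This section adapts the wave packet method of Koch and Tataru [KT] and the time partition of Tataru [T]. We give the proof because the transport term may have higher order than the dispersive term.

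For a real vector field $Z$ and a symmetric matrix field $A$, define
$$\begin{aligned}
m=\tfrac12:&\qquad \nu=1,& \beta(t)&=1+|Z|_{4/3}+\lambda^{-1}\|\nabla^2A\|_\infty,\\
m=\tfrac32:&\qquad \nu=\lambda^{1/2},& \beta(t)&=1+\|Z\|_{W^{1,\infty}}+\|\nabla^2A\|_\infty .
\end{aligned}$$

**Proposition 6.** Suppose that $A$ is bounded and uniformly positive, that $\int_I\beta\lesssim1$, and that
$$|A(t,x)-A(t',x')|\lesssim(|t-t'|+|x-x'|)^{1/8}.\tag{3.1}$$
If $(L_Z+i\lambda^m\mathrm{Op}(\gamma_A))w=F$, then for admissible $(p,q)$,
$$\|\Pi w\|_{L^pL^q}\lesssim(\nu\lambda^{2-m})^{1/p}\big(\|w\|_{L^\infty L^2}+\nu^{-1}\|F\|_{L^1L^2}\big).$$

Integration along the flow of $Z$ shows that (3.1) holds whenever
$$\|A\|_{L^\infty C^{1/4}}+\|Z\|_{L^2L^\infty}+\|L_ZA\|_{L^2L^\infty}\lesssim1 .\tag{3.2}$$
Below, $\mathcal J_\ell$ denotes convolution in $x$ with a smooth, even, nonnegative, compactly supported kernel of mass one, at scale $\ell$. It preserves (3.1) and positivity.

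*Proof.* **Step 1: smoothing.** Let $\ell=(\lambda^{m-2}/\nu)^{1/2}$. Thus $\ell=\lambda^{-3/4}$ if $m=\frac12$, and $\ell=\lambda^{-1/2}$ if $m=\frac32$. Put $Z^\flat=\mathcal J_\ell Z$ and $\gamma^\flat=\gamma_{\mathcal J_\ell A}$. In both cases,
$$\begin{gathered}
\lambda\|Z-Z^\flat\|_\infty+\lambda^m\|\gamma_A-\gamma^\flat\|_\infty+\lambda^{m-1}\|\nabla A\|_\infty\lesssim\nu\beta,\\
\ell^{j-1}\|\nabla^jZ^\flat\|_\infty\lesssim_j\beta\quad(j\ge1),\\
\lambda\ell^j\|\nabla^jZ^\flat\|_\infty+\lambda^m\ell^j\|\nabla_x^j\gamma^\flat\|_\infty\lesssim_j\nu\beta\quad(j\ge2).
\end{gathered}\tag{3.3}$$
Here we used $\|\nabla A\|_\infty^2\lesssim\|\nabla^2A\|_\infty$, and the chain rule with interpolation for $\gamma^\flat$.

Let $H=Z^\flat\cdot\xi+\lambda^m\gamma^\flat(t,x,\xi/\lambda)$. By Lemma 4 and (3.3),
$$\|(\partial_t+iH^w)\Pi w\|_2\lesssim\|F\|_2+\nu\beta\|w\|_2 .\tag{3.4}$$
The Weyl operator $H^w$ is a symmetric transport operator with smooth coefficients, plus a bounded symmetric operator. Its propagator $U(t,t')$ is unitary.

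Fix a small $\delta>0$, independent of $\lambda$. Split $I$ into $O(\nu/\delta)$ intervals $J$ such that
$$\nu\int_J\beta\le\delta,\qquad\|F\|_{L^1(J;L^2)}\le\nu^{-1}\|F\|_{L^1(I;L^2)}.$$
In particular $|J|\le\delta/\nu$.

Let $\widetilde\Pi$ be a real smooth frequency cutoff to $\lambda/32\le|\xi|\le32\lambda$, with $\widetilde\Pi\Pi=\Pi$. We claim that
$$\|\widetilde\Pi U(t,t')\widetilde\Pi\|_{L^1\to L^\infty}\lesssim\big(\lambda^{2-m}/|t-t'|\big)^{d/2},\qquad t,t'\in J.\tag{3.5}$$
Given (3.5), the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality bound $\widetilde\Pi U(\cdot,t'):L^2\to L^p(J;L^q)$ by $C\lambda^{(2-m)/p}$. Duhamel's formula, (3.4), and summation of $p$-th powers over $J$ then prove the proposition.

**Step 2: rescaling.** By duality we may take $\tau=t-t'>0$. If $\tau\lambda^m\le1$, then (3.5) follows from Bernstein's inequality. Otherwise put
$$\varrho=(\tau\lambda^{m-2})^{1/2}\le\ell,\qquad R=\lambda\varrho\ge1 .$$
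Write time as $t'+\tau\theta$, and rescale space by $\varrho$. The Hamiltonian becomes
$$\widetilde H=z\cdot\xi+\Gamma,\qquad z=\frac\tau\varrho Z^\flat(t'+\tau\theta,\varrho x),\qquad\Gamma=R^2\gamma^\flat(t'+\tau\theta,\varrho x,\xi/R).$$
Set $\omega(\theta)=\tau\nu\beta(t'+\tau\theta)$, so that $\int_0^1\omega\le\delta$. By (3.3),
$$\begin{gathered}
|\nabla^jz|\lesssim\omega\quad(j\ge1),\qquad R|\nabla^jz|\lesssim\omega\quad(j\ge2),\\
|\nabla_x\Gamma|\lesssim R\omega,\qquad|\nabla_\xi^n\Gamma|\lesssim1\quad(n\ge2),\\
|\nabla_x^j\nabla_\xi^n\Gamma|\lesssim\omega\quad(j\ge1,\ j+n\ge2).
\end{gathered}\tag{3.6}$$
It suffices to bound the time-one propagator from $L^1$ to $L^\infty$, uniformly on functions with spectrum in $R/32\le|\xi|\le32R$.

**Step 3: the rays spread.** Let $(x^\theta,\xi^\theta)$ be the Hamiltonian trajectory starting at $(x^0,\xi^0)$, with $2^{-7}R\le|\xi^0|\le2^7R$. By (3.6), $|\xi^\theta-\xi^0|\lesssim\delta R$. Also
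$$\varrho|x^\theta-x^0|\lesssim\int_J(\|Z\|_\infty+\lambda^{m-1})\,dt\lesssim\delta .$$
Along the trajectory, $\widetilde H_{xx}$ and $\widetilde H_{x\xi}$ are $O(\omega)$, and $\widetilde H_{\xi\xi}$ is $O(1)$. The linearized equations give $\partial\xi^\theta/\partial\xi^0=\mathrm{Id}+O(\delta)$. Together with (3.1), they then give
$$\frac{\partial x^1}{\partial\xi^0}=\int_0^1\Gamma_{\xi\xi}\,d\theta+O(\delta)=\gamma^\flat_{\xi\xi}(t',\varrho x^0,\xi^0/R)+O(\delta^{1/8}).$$
The Hessian on the right is uniformly invertible, since $m\notin\{0,1\}$.

Cover $\Omega=\{2^{-6}R\le|\xi^0|\le2^6R\}$ by $O(1)$ balls whose radius is a small multiple of $R$. If $\delta$ is small, then on each ball $\partial x^1/\partial\xi^0$ is close to one fixed invertible matrix. Hence $\xi^0\mapsto x^1$ is injective on that ball, with Jacobian bounded below. Consequently,
$$\sup_{x^0,y}\int_\Omega\langle y-x^1\rangle^{-d-1}\,d\xi^0\lesssim1 .\tag{3.7}$$

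**Step 4: packets remain localized.** Fix a Schwartz function $\phi$ with spectrum in $|\xi|\le2^{-7}$ and $\|\phi\|_2^2=(2\pi)^{-d}$. Put $\phi_{x^0,\xi^0}(y)=e^{i\xi^0\cdot(y-x^0)}\phi(y-x^0)$.

Up to a scalar of modulus one, this packet evolves into $e^{i\xi^\theta\cdot(y-x^\theta)}\phi^\theta(y-x^\theta)$, where
$$(\partial_\theta+i\mathsf r^w)\phi^\theta=0,\qquad\phi^0=\phi .$$
Here $\mathsf r(x,\xi)$ is $\widetilde H(x^\theta+x,\xi^\theta+\xi)$ minus its first-order Taylor polynomial at $(0,0)$. Thus
$$\mathsf r=\big(z(x^\theta+x)-z(x^\theta)\big)\cdot\xi+\mathsf r_1 .$$
The symbol $\mathsf r_1$ vanishes to second order at the origin. By (3.6), its derivatives of order at least two are $O(1+\omega)$.

Let $E_n=\sum_{|\alpha|+|\alpha'|\le n}\|x^\alpha D^{\alpha'}\phi^\theta\|_2$. We claim that
$$\|[x^\alpha D^{\alpha'},\mathsf r^w]\phi^\theta\|_2\lesssim(1+\omega)E_n\qquad(|\alpha|+|\alpha'|\le n).$$
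For the transport part, this follows from the Leibniz rule and (3.6), because its coefficient is $O(\omega|x|)$.

The commutator with $\mathsf r_1^w$ is a sum of operators $(\partial^\iota\mathsf r_1)^w$, with $|\iota|\ge1$, composed with monomials of degree at most $n-|\iota|$. If $|\iota|\ge2$, apply the Calderón–Vaillancourt theorem. If $|\iota|=1$, first write $\partial^\iota\mathsf r_1=\sum_j(c_jx_j+\tilde c_j\xi_j)$, where $c_j,\tilde c_j$ and all their derivatives are $O(1+\omega)$. The same theorem then proves the claim.

Since $\mathsf r^w$ is symmetric, Gronwall's inequality gives $E_n\lesssim_n1$. Hence $|\phi^1(y)|\lesssim\langle y\rangle^{-d-1}$.

Finally, a function $v$ with spectrum in $R/32\le|\xi|\le32R$ satisfies
$$v=\iint_{\mathbb R^d\times\Omega}\langle v,\phi_{x^0,\xi^0}\rangle\phi_{x^0,\xi^0}\,dx^0d\xi^0,\qquad\int\sup_{\xi^0}|\langle v,\phi_{x^0,\xi^0}\rangle|\,dx^0\lesssim\|v\|_1 .$$
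By (3.7), its evolution at time one is bounded by $C\|v\|_1$. Undoing the scaling gives the factor $\varrho^{-d}$ in (3.5). ∎

## 4. Gravity-capillary waves: proof of (1.4)

Put $b(t)=1+|\eta|_{r+1/2}+|\psi|_r$, so that $\|b\|_{L^2}\lesssim1$. For small $\varepsilon>0$,
$$|\eta|_{2+2\varepsilon}\lesssim1,\qquad|\partial_t\eta|_{1+\varepsilon}+|V|_{1+\varepsilon}\lesssim b .$$
The first bound is Sobolev embedding. The second follows from the Zygmund estimate for $G(\eta)\psi$ in [PN1, Proposition 2.21] and the formulas for $B$ and $V$.

**Proposition 7.** There is a map $\kappa=x+W$ such that
$$\|W'\|_\infty\le\tfrac12,\qquad|W|_{2+\varepsilon}\lesssim1,\qquad|\partial_tW|_{1+\varepsilon}\lesssim b,\qquad|\kappa'A\kappa'^T|_{2+\varepsilon}\lesssim1 .$$

The last bound is one derivative better than the bounds on the individual factors.

*Proof.* Put $\eta^\sharp=(1-S_n)\eta$, so that $|\eta^\sharp|_{2+\varepsilon}\lesssim2^{-n\varepsilon}$. At each time we solve
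$$W=T_X\eta^\sharp,\qquad X=(\mathrm{Id}+W')A\zeta .\tag{4.1}$$
We have $|T_X\eta^\sharp|_{2+\varepsilon}\lesssim2^{-n\varepsilon}\|X\|_\infty$. For a fixed large $n$, the right side of (4.1) is therefore an affine contraction on $C^{2+\varepsilon}$. Its fixed point has norm $O(2^{-n\varepsilon})$.

Subtract (4.1) at two times and absorb the small term. This gives
$$|W(t)-W(t')|_{1+\varepsilon}\lesssim|\eta(t)-\eta(t')|_{1+\varepsilon},$$
which proves the bound on $\partial_tW$.

Write $\equiv$ for equality modulo terms bounded in $C^{2+\varepsilon}$. Differentiating (4.1) gives
$$\partial_jW=T_X\zeta_j-T_XS_n\zeta_j+T_{\partial_jX}\eta^\sharp\equiv T_X\zeta_j .$$
Now $\kappa'A\kappa'^T=\Phi(W',\zeta)$, where
$$\Phi(P,\zeta)=(\mathrm{Id}+P)(\mathrm{Id}+\zeta\zeta^T)^{-1}(\mathrm{Id}+P)^T .$$
The functions $W'$, $\zeta$ and $X$ are bounded in $C^{1+\varepsilon}$. Bony's paralinearization theorem and the composition rule for paraproducts therefore have remainders in $C^{2+2\varepsilon}$. They give
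$$\Phi(W',\zeta)\equiv T_{\partial_P\Phi}W'+T_{\partial_\zeta\Phi}\zeta\equiv\sum_jT_{\Psi_j}\zeta_j,\qquad\Psi_j=\partial_P\Phi[Xe_j^T]+\partial_{\zeta_j}\Phi .$$
Since $X=\kappa'A\zeta$,
$$\Psi_j=Xe_j^TA\kappa'^T+\kappa'Ae_jX^T-\kappa'A(\zeta e_j^T+e_j\zeta^T)A\kappa'^T=0 .$$
Hence $\Phi(W',\zeta)\equiv0$. ∎

The first two derivatives of $\kappa^{-1}$ are bounded, and $Z=(\partial_tW+\kappa'V)\circ\kappa^{-1}$. Therefore
$$\|A^\kappa\|_{W^{2,\infty}}\lesssim1,\qquad\|Z\|_{W^{1,\infty}}+\|L_ZA^\kappa\|_\infty\lesssim b .$$
By (3.2), the pair $(Z,A^\kappa)$ satisfies the hypotheses of Proposition 6 with $m=\frac32$.

Lemma 5 with $\rho=1$ bounds the source term for $v=\mathcal Ku_k$ by $\|f_k\|_2+(b+\lambda^{1/2})\mathsf u_k$. For large $k$, (2.1) and Proposition 6 give
$$\|u_k\|_{L^pL^q}\lesssim\|\Pi v\|_{L^pL^q}\lesssim\lambda^{1/p}\big(\|\mathsf u_k\|_{L^\infty}+\lambda^{-1/2}\|f_k\|_{L^1L^2}\big).$$
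Bernstein's inequality handles the remaining $k$. This proves (1.4). ∎

## 5. Gravity waves: proof of (1.2)

Put $b(t)=1+\|\mathbf U(t)\|_{\mathcal C^r}$, so that $\int_Ib^2\lesssim1$. Fix
$$0<\varepsilon<\min\big(\tfrac18,\ r-1,\ s-\tfrac d2-\tfrac34\big).$$
Let $\Lambda=\big((1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2\big)^{1/2}$.

### 5.1. Known facts

We use three facts about the system. The first is the set of identities from [ABZ3, §4]:
$$L_VB=a-g,\qquad L_VV=-a\zeta,\qquad L_V\zeta_j=\partial_jB-\zeta\cdot\partial_jV .\tag{5.1}$$

The second is the tame estimate for the Taylor coefficient in [ABZ4]. For $s>\frac d2+\frac34$ and $r>1$,
$$\|a-g\|_{H^{s-1/2}}\lesssim1,\qquad|a|_{1/2}+\|L_Va\|_\infty\lesssim b .\tag{5.2}$$

The third is the conclusion of Step 2 in the proof of [A1, Proposition 3.1]:
$$|V-T_QL_V\zeta|_{3/2}\lesssim b^2,\qquad Q=(\Lambda\,\mathrm{Id}-i\zeta\xi^T)^{-1}.\tag{5.3}$$
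The matrix $Q$ is smooth in $\zeta$ and homogeneous of degree $-1$ in $\xi$. The operator $T_Q$ preserves real functions.

Sobolev embedding and (5.1) also give
$$|(a,\zeta)|_{1/4+\varepsilon}+|(V,B)|_{3/4+\varepsilon}\lesssim1,\qquad|\zeta|_{1/2}+|L_V\zeta|_\varepsilon+|(V,B)|_{1+\varepsilon}\lesssim b .\tag{5.4}$$

### 5.2. Coefficients that are material derivatives

Put $\mathcal L=\partial_t+T_V\cdot\nabla$.

**Lemma 8.** If $\sigma$ is homogeneous of degree $l$ and $\alpha\in\mathbb R$, then
$$|T_\sigma F|_{\alpha-l}\lesssim\|\sigma\|_\infty|F|_\alpha,\qquad|T_{\nabla_x\sigma}F|_{\alpha-l-1/2}\lesssim|\sigma|_{1/2}|F|_\alpha,\tag{5.5}$$
$$|[\mathcal L,T_\sigma]F|_{\alpha-l}\lesssim(b\|\sigma\|_\infty+\|L_V\sigma\|_\infty)|F|_\alpha .\tag{5.6}$$
For $0<\alpha<1$,
$$|(L_V-\mathcal L)F|_\alpha\lesssim b|F|_\alpha .\tag{5.7}$$

*Proof.* Estimates (5.5) follow by applying Lemma 4(a) to each term $\mathsf T_k=(S_{k-3}\sigma)(x,D)\Delta_k$. For the second one, use $\|S_{k-3}\nabla_x\sigma\|_\infty\lesssim2^{k/2}|\sigma|_{1/2}$. Estimate (5.7) follows from Bony's decomposition of $V\cdot\nabla F$.

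For (5.6), note that $[\mathcal L,\mathsf T_k]$ involves only input and output blocks of index $k+O(1)$. On such blocks, $L_V-\mathcal L=O(b)$. Lemma 4(b) therefore gives
$$[\mathcal L,\mathsf T_k]=O\big(2^{kl}(b\|\sigma\|_\infty+\|L_VS_{k-3}\sigma\|_\infty)\big).$$
The same lemma gives $[L_V,S_{k-3}]=O(b)$, and (5.6) follows. ∎

**Definition.** A function or symbol $F$ is *controlled* if
$$|F|_{1/4}\lesssim1,\qquad|F|_{1/2}+\|L_VF\|_\infty\lesssim b .$$
It is *exact* if $F=L_V\varphi+e$, where
$$|\varphi|_{3/4+\varepsilon}\lesssim1,\qquad|\varphi|_{1+\varepsilon}\lesssim b,\qquad|e|_{3/4}\lesssim b^2 .\tag{5.8}$$
By (5.7), replacing $L_V$ with $\mathcal L$ does not change the notion of exactness.

**Lemma 9.**

(a) If $\sigma$ is controlled and homogeneous of degree zero, and $F$ is exact, then $T_\sigma F$ is exact.

(b) Let the vector $F$ be controlled and exact. Let $\Phi$ be smooth near a fixed compact set containing its range. Then $\Phi(F)$ is controlled and exact. If $\Phi$ also depends smoothly on $\xi$, with compact support in $\xi$, the same holds in symbol norms.

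(c) The functions $a$ and $\zeta$ are controlled and exact.

*Proof.* (a) If $F=\mathcal L\varphi+e$, then
$$T_\sigma F=\mathcal L(T_\sigma\varphi)-[\mathcal L,T_\sigma]\varphi+T_\sigma e .$$
Now apply Lemma 8.

(b) The chain rule shows that $\Phi(F)$ is controlled. Extend $\Phi$ to a smooth compactly supported function. Telescoping gives
$$\Phi(F)-T_{\Phi'(F)}F=\Phi(S_0F)+\sum_{k\ge1}d_k\,\Delta_kF,$$
where
$$d_k=\int_0^1\Phi'(S_{k-1}F+\theta\Delta_kF)\,d\theta-S_{k-3}\Phi'(F).$$
Both $d_k$ and $\Delta_kF$ are bounded by $Cb2^{-k/2}$, and their gradients by $Cb2^{k/2}$. Thus $|d_k\Delta_kF|_{3/4}\lesssim b^22^{-k/4}$, and
$$|\Phi(F)-T_{\Phi'(F)}F|_{3/4}\lesssim b^2 .$$
Part (a) now gives exactness. The construction is linear in $\Phi$, so it commutes with $\xi$-derivatives and preserves the support in $\xi$.

(c) By (5.1), (5.2) and (5.4), both $a$ and $a\zeta$ are controlled and exact. Since $a\ge c$, part (b) applies to $\zeta=(a\zeta)/a$. ∎

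### 5.3. The coordinates

**Proposition 10.** There is a map $\kappa=x+W$ with $\|W'\|_\infty\le\frac12$ such that $\kappa'$ is controlled and exact, and
$$|L_V\kappa|_{1+\varepsilon}\lesssim b,\qquad|L_V\kappa|_{3/2}\lesssim b^2 .\tag{5.9}$$

*Proof.* **Step 1: a primitive of $V$.** Put $Y=T_Q\zeta$. Then $|Y|_{5/4+\varepsilon}\lesssim1$ and $|Y|_{3/2}\lesssim b$. Moreover,
$$\mathcal LY=T_QL_V\zeta+T_Q(\mathcal L-L_V)\zeta+[\mathcal L,T_Q]\zeta .$$
For $\alpha\in\{\varepsilon,\frac12\}$, Lemma 8 bounds the last two terms in $C^{1+\alpha}$ by $Cb|\zeta|_\alpha$. By (5.3) and (5.4),
$$|\mathcal LY|_{1+\varepsilon}\lesssim b,\qquad|V-\mathcal LY|_{3/2}\lesssim b^2 .$$

Put $Y^\sharp=(1-S_n)Y$ and $E=V-\mathcal LY^\sharp$. The function $\mathcal LS_nY=S_n\mathcal LY+[T_V\cdot\nabla,S_n]Y$ has spectrum in $|\xi|\lesssim2^n$ and is bounded by $Cb$. Hence
$$|E|_{1+\varepsilon}\le C_nb,\qquad|E|_{3/2}\le C_nb^2 .$$

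**Step 2: the fixed point.** Since $|Y^\sharp|_{5/4}\lesssim2^{-n\varepsilon}$, for large $n$ the equation
$$W=-T_{\mathrm{Id}+W'}Y^\sharp\tag{5.10}$$
is solved by contraction in $C^{5/4}$. The solution satisfies $|W|_{5/4}\lesssim2^{-n\varepsilon}$. By (5.5), it also satisfies $|W|_{3/2}\lesssim b$. It is smooth in $x$ and differentiable in $t$, because $Y^\sharp$ is.

**Step 3: the new transport field.** Bony's decomposition reads
$$W'V=T_V\cdot\nabla W+T_{W'}V+\mathcal R(W',V),\qquad|\mathcal R(W',V)|_{1+\alpha}\lesssim b|W'|_\alpha\quad(\alpha>0).$$
Insert this and (5.10) into $L_V\kappa=V+\partial_tW+W'V$. Since $V+T_{W'}V=S_0V+T_{\kappa'}V$, we obtain
$$L_V\kappa=S_0V+T_{\kappa'}E-[\mathcal L,T_{\kappa'}]Y^\sharp+\mathcal R(W',V).\tag{5.11}$$

The identity $L_V\kappa'=(L_V\kappa)'-\kappa'V'$ gives $\|L_V\kappa'\|_\infty\lesssim b+|L_V\kappa|_{1+\varepsilon}$. Therefore (5.6) and (5.11) imply
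$$|L_V\kappa|_{1+\varepsilon}\le C_nb+C2^{-n/4}\big(b+|L_V\kappa|_{1+\varepsilon}\big),$$
with $C$ independent of $n$. Fix $n$ large and absorb the last term.

This proves the first bound in (5.9), and shows that $\kappa'$ is controlled. Estimating (5.11) in $C^{3/2}$ now gives the second bound.

**Step 4: exactness.** We have
$$\partial_jY^\sharp=T_{i\xi_jQ}\zeta+T_{\partial_{x_j}Q}\zeta-\partial_jS_nY,\qquad\partial_jW=-T_{\kappa'}\partial_jY^\sharp-T_{\partial_j\kappa'}Y^\sharp .$$
By (5.5), every term except the first on each right side is bounded in $C^{3/4}$ by $Cb^2$. Lemma 9 shows first that $\partial_jY^\sharp$ is exact, and then that $\partial_jW$ is exact. ∎

Define $Z$ and $A^\kappa$ as in Lemma 5. From $Z'=((L_V\kappa)'\kappa'^{-1})\circ\kappa^{-1}$ we get
$$\|Z\|_{W^{1,\infty}}\lesssim b,\qquad|Z|_{3/2}\lesssim b^2 .\tag{5.12}$$
The matrix $\kappa'A\kappa'^T$ is controlled. Hence $|A^\kappa|_{1/2}\lesssim b$, and $(Z,A^\kappa)$ satisfies (3.2).

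The symbol $\gamma_{A^\kappa}(t,\kappa(t,x),\xi)$ is a smooth function of $(a,\zeta,\kappa')$ and $\xi$. It is therefore exact, by Lemma 9(b). Composition with $\kappa^{-1}$ preserves the bounds (5.8), since $|\kappa'|_{1/4}\lesssim1$. We conclude that
$$\gamma_{A^\kappa}=L_Z\varphi+e,\tag{5.13}$$
with compactly supported symbols $\varphi,e$ satisfying (5.8).

### 5.4. The normal form

Let $\lambda=2^k$ be large. Put
$$\mu=\lambda^{2/3},\qquad\mathcal J=\mathcal J_{1/\mu},\qquad A^\circ=\mathcal JA^\kappa,\qquad\varphi^\sharp=(1-\mathcal J)\varphi .$$
Abbreviate $\gamma^*=\gamma_{A^\kappa}$ and $\gamma^\circ=\gamma_{A^\circ}$. We have
$$\lambda^{-1}\|\nabla^2A^\circ\|_\infty\lesssim\lambda^{-1}\mu^{3/2}b=b .$$
Together with (5.12), this shows that $(Z,A^\circ)$ satisfies the hypotheses of Proposition 6 with $m=\frac12$.

The standard mollifier bounds give
$$\begin{gathered}
\|\gamma^*-\gamma^\circ\|_\infty\lesssim b\mu^{-1/2},\qquad[\gamma^\circ]_1\lesssim b\mu^{1/2},\\
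\|\varphi^\sharp\|_\infty\lesssim\min(\mu^{-3/4-\varepsilon},\,b\mu^{-1}),\qquad[\varphi^\sharp]_1\lesssim b .
\end{gathered}\tag{5.14}$$

By (5.13),
$$\gamma^*-\gamma^\circ-L_Z\varphi^\sharp=[L_Z,\mathcal J]\varphi+(1-\mathcal J)e+(\mathcal J\gamma^*-\gamma^\circ).$$
We bound the three terms in $L^\infty$.

- The first is at most $C\mu^{-1}\|\nabla Z\|_\infty\|\nabla_x\varphi\|_\infty\lesssim b^2\mu^{-1}$.
- The second is at most $Cb^2\mu^{-3/4}$.
- For the third, expand $\gamma_{A^\kappa(y)}$ about the matrix $A^\circ(x)$ inside the convolution. The linear term averages to zero, and the remainder is at most $Cb^2\mu^{-1}$.

Since $\mu^{-3/4}=\lambda^{-1/2}$, it follows that
$$\lambda^{1/2}\|\gamma^*-\gamma^\circ-L_Z\varphi^\sharp\|_\infty\lesssim b^2 .\tag{5.15}$$

Now set
$$P^*=\lambda^{1/2}\mathrm{Op}(\gamma^*),\qquad P^\circ=\lambda^{1/2}\mathrm{Op}(\gamma^\circ),\qquad N=\lambda^{1/2}\mathrm{Op}(\varphi^\sharp).$$
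Let $v=\mathcal Ku_k$ and $F=(L_Z+iP^*)v$. Lemma 5 with $\rho=\frac12$ gives $\|F\|_2\lesssim\|f_k\|_2+b\,\mathsf u_k$.

Define $w=(1+iN)v$. By (5.14), $N=O(\lambda^{-2\varepsilon/3})$ uniformly in time. For large $\lambda$, (2.1) therefore gives
$$\|w\|_2\lesssim\|u_k\|_2,\qquad\|u_k\|_q\lesssim\|\Pi w\|_q .$$

A direct computation gives
$$(L_Z+iP^\circ)w=(1+iN)F+i\big([L_Z,N]-(P^*-P^\circ)\big)v+N(P^*-P^\circ)v-[P^\circ,N]v .$$
Each of the three operators acting on $v$ is $O(b^2)$.

- For $[L_Z,N]-(P^*-P^\circ)$, use Lemma 4(b), (5.14) and (5.15).
- By (5.14), $N(P^*-P^\circ)=O(\lambda\cdot b\mu^{-1}\cdot b\mu^{-1/2})=O(b^2)$.
- By Lemma 4(a), $[P^\circ,N]=O([\varphi^\sharp]_1+\|\varphi^\sharp\|_\infty[\gamma^\circ]_1)=O(b)$.

Proposition 6 now yields
$$\|u_k\|_{L^pL^q}\lesssim2^{3k/(2p)}\Big(\|u_k\|_{L^\infty L^2}+\int_I(\|f_k\|_2+b^2\mathsf u_k)\,dt\Big).\tag{5.16}$$
For bounded $k$, the same inequality follows from Bernstein's inequality.

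### 5.5. Summation

By Lemma 4(a), $\lambda^{1/2}\mathrm{Op}(\gamma_A)$ is symmetric up to $O(b)$. Thus (2.4) gives the energy inequality
$$\|u_k(t)\|_2\le\|u_k(0)\|_2+C\int_0^t(\|f_k\|_2+b\,\mathsf u_k)\,dt' .$$
For bounded $k$ this is immediate from (1.1).

Multiply by $2^{ks'}$ and take the $\ell^2$ norm in $k$. The inequalities of Minkowski and Gronwall give
$$\Big(\sum_k2^{2ks'}\|u_k\|_{L^\infty L^2}^2\Big)^{1/2}\lesssim\|u(0)\|_{H^{s'}}+\|f\|_{L^1H^{s'}} .$$
Summing (5.16) in the same way, and using $b^2\in L^1$ and $p\ge2$, proves (1.2). ∎

## 6. The nonlinear estimates

**Proof of (1.3).** Put
$$U_s=\langle D\rangle^sV+T_\zeta\langle D\rangle^sB,\qquad u=\langle D\rangle^{-s}\big(U_s-iT_{\sqrt{a/\Lambda}}\langle D\rangle^s\zeta\big).$$
For $s>\frac d2+\frac34$ and $r>1$, this function solves (1.1) with $\|u\|_{H^s}\lesssim1$ and $\|f\|_{H^s}\lesssim b$. This is the reduction of [ABZ4], restated in [A2, §1.2].

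Let $\rho=s-\frac d2+\frac1{2p}$. Estimate (1.2) and Bernstein's inequality give $\|u\|_{L^pC^\rho}\lesssim1$. Since $b^{1/2}\in L^4$, it suffices to prove
$$\|\mathbf U\|_{\mathcal C^\rho}\lesssim|u|_\rho+b^{1/2}.\tag{6.1}$$

All symbols involved are bounded in $C^{1/4}$, so the remainders of the symbolic calculus gain a quarter of a derivative. They are controlled by the Sobolev norms, because $\rho-\frac14\le s-\frac d2$. Taking real and imaginary parts of $u$ gives
$$|U_s|_{\rho-s}+|\zeta|_{\rho-1/2}\lesssim|u|_\rho+1 .$$

Next let $E_0=\operatorname{div}V+T_\Lambda B$, so that $\|E_0\|_{H^{s-1}}\lesssim1$. By [ABZ3, §4] and [ABZ4, §1.5], respectively,
$$\|G(\eta)B+\operatorname{div}V\|_{H^{s-1/2}}\lesssim1,\qquad\|G(\eta)B-T_\Lambda B\|_{H^{s-1/2}}\lesssim b .$$
Thus $\|E_0\|_{H^{s-1/2}}\lesssim b$, and interpolation gives $|E_0|_{\rho-1}\lesssim b^{1/2}$. Consequently,
$$\big|\operatorname{div}U_s-T_{i\zeta\cdot\xi-\Lambda}\langle D\rangle^sB\big|_{\rho-s-1}\lesssim b^{1/2}.$$
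The symbol $i\zeta\cdot\xi-\Lambda$ is elliptic. This bounds $|B|_\rho$, and then $|V|_\rho$, as required. The identity $\nabla\psi=V+B\zeta$ completes the proof of (6.1). ∎

**Proof of (1.5).** We use the reduction of [PN1, §3], valid for $s>\frac d2+\frac32$ and $r>2$. It provides real elliptic paradifferential operators $T_{\mathfrak p}$ and $T_{\mathfrak q}$, of orders $\frac12$ and $0$, whose principal symbols depend smoothly on $\zeta$. The function
$$u=T_{\mathfrak p}\eta+iT_{\mathfrak q}(\psi-T_B\eta)$$
solves (1.1) with an additional symbol of order $\frac12$, and with a source bounded in $H^s$ by $Cb$.

The additional symbol involves at most two derivatives of $\eta$, which are bounded. Moving it to the right side gives $\|f\|_{H^{s-1/2}}\lesssim b$. Thus (1.4) and Bernstein's inequality give $\|u\|_{L^pC^\rho}\lesssim1$ for $\rho<s-\frac d2+\frac1p$.

By ellipticity,
$$|\eta|_{\rho+1/2}+|\psi|_\rho\lesssim|u|_\rho+|\eta|_\rho+|\psi|_{\rho-1/2}.$$
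The last two terms are bounded by Sobolev embedding. ∎

**Proof of Corollary 3.** For a smooth solution on $[0,T]$, let $M_T$ be the $L^\infty$ Sobolev norm and $N_T$ the $L^2$ Hölder norm in the relevant theorem. In case (b), take $1<r<s-\frac38$.

In each case we can choose an admissible $p\in(2,4]$ for which (1.3) or (1.5) controls a Hölder exponent larger than $r$. Hölder's inequality in time gives
$$N_T\le T^{1/2-1/p}\mathcal F(M_T+N_T),$$
with $\mathcal F$ nondecreasing. The tame energy estimates of [ABZ4] and [PN1, Theorem 1.1] give
$$M_T\le\mathcal F\big(\mathcal F(M_0)+T^{1/2}\mathcal F(M_T+N_T)\big).$$
A continuity argument bounds both norms on a time interval depending only on $M_0$ and the initial depth and Taylor constants.

The remaining steps are regularization of the data, contraction in weaker norms, and passage to the limit. We quote them.

- For gravity waves they are carried out in [ABZ4]. They apply to every gain up to the flat one, as recorded in [A1, §1.2] and used in [A2]. This gives (a). Estimate (1.3) passes to the limit by lower semicontinuity, which gives (b).
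- For gravity-capillary waves, see [PN1, §§1.2 and 5] and [PN2]. The only input left open there is the semiclassical estimate for (1.1). Theorem 2 supplies it at every Sobolev index, including the index $s-\frac32$ used for differences of solutions. This gives (c). ∎
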